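\documentclass[11pt,english]{smfart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem*{theor}{\bf Main Theorem}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\p{{\mathbb P}}
\def\Qb{{\bar{\mathbb Q}}}
\def\hh{\widehat h}
\def\hT{\widehat T}
\def\hx{{\hat x}}
\def\Y{{\mathcal Y}}
\def\re{\operatorname{Re}}

\title[Small specializations]{Small specializations of points and curves for
endomorphisms of the projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a one-parameter family of polarized endomorphisms, a subvariety of positive
canonical height on the generic fiber can have small height only at parameters
of bounded height. This is due to Call and Silverman for points and to Gauthier
and Vigny in general.

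We prove that, for every family of endomorphisms of $\p^2$, there are only
finitely many such parameters, unless the point lies on a special curve or the
curve is weakly special. We also prove the DeMarco--Mavraki conjecture, over
$\C$, for one-dimensional subvarieties of families of endomorphisms of $\p^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be $\Qb$ or $\C$, and let $S$ be a smooth irreducible quasi-projective
$k$-variety with geometric generic point $\eta$. A \emph{family of
endomorphisms of $\p^2$} is a morphism $f(t,x)=(t,f_t(x))$ of $S\times\p^2$ in
which every $f_t$ has the same degree $d\ge2$. A \emph{marked point} is a
morphism $a:S\to\p^2$.

Suppose that $k=\Qb$ and $\dim S=1$, and let $h_S$ be a height of degree $1$ on
$S$. For a subvariety $\Y\subset S\times\p^2$ dominating $S$, the canonical
heights of the fibers satisfy
\begin{equation}\label{eq:limit}
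\lim_{h_S(t)\to\infty}\hh_{f_t}(Y_t)/h_S(t)=\hh_{f_\eta}(Y_\eta).
\end{equation}
This was proved for all polarized families, by Call and Silverman \cite{CS} for
points and by Gauthier and Vigny \cite{GV1} for subvarieties. When the limit is
positive, the parameters at which $Y_t$ is preperiodic have bounded height, so
finitely many of them have a given degree. Formula \eqref{eq:limit} does not say
whether there are finitely many in all. That is a problem of unlikely
intersections, which goes back to Zhang \cite{Z3}, Masser and Zannier
\cite{MZ}, and Baker and DeMarco \cite{BD}. DeMarco and Mavraki \cite{DM1} have
conjectured the general answer.

\medskip

Much is known for products of maps of $\p^1$, see \cite{GNY,FG,JX,MS,DM2} and
the recent preprint \cite{DAO}. On $\p^2$, Noytaptim and Zhong \cite{NZ} study
families of polynomial skew products, and Dujardin, Favre and Ruggiero
\cite{DFR} treat a fixed regular polynomial map under a condition at infinity.
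Gauthier, Taflin and Vigny \cite{GTV} and Gauthier and Taflin \cite{GT} prove
sparsity theorems in the space of all maps.

\medskip

An endomorphism $f$ of $\p^2$ is a \emph{Latt\`es map} if
$f\circ\theta=\theta\circ\phi$, where $\phi$ is an endomorphism of an abelian
surface $A$ and $\theta:A\to\p^2$ is a finite Galois morphism. An irreducible
curve $C$ is \emph{special} if it is preperiodic, or if $f$ is a Latt\`es map
and $C$ is the image under $\theta$ of a torsion translate of an elliptic curve.
Our main result holds for every family.

\begin{theor}
Let $f$ be a family of endomorphisms of $\p^2$ over a curve $S$ and let $a$ be a
marked point, both defined over $\Qb$. Assume that $\hh_{f_\eta}(a_\eta)>0$ and
that $a_\eta$ lies on no special curve of $f_\eta$. Then there is
$\varepsilon>0$ such that
\[\hh_{f_t}(a(t))\ge\varepsilon\max\{1,h_S(t)\}\]
for all but finitely many $t\in S(\Qb)$.
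\end{theor}

A marked point of positive height on a special curve is preperiodic at
infinitely many parameters (see \cite{DM1}), so the exception is necessary. The
same proof gives the following.

\begin{theorem}\label{tm:complex}
Let $f$ be a family of endomorphisms of $\p^2$ over a complex curve $S$ and let
$a$ be a marked point. If $a(t)$ is $f_t$-preperiodic for infinitely many
$t\in S(\C)$, then either $a_\eta$ is preperiodic, or it has positive height and
lies on a special curve.
\end{theorem}

This is the conjecture of \cite{DM1} for one-dimensional subvarieties and
$N=2$. For constant families, the two statements are the dynamical Bogomolov and
Manin--Mumford conjectures on $\p^2$.

Call a curve $C$ \emph{weakly special} if the curves $f^n(C)$ have bounded
degree, or if $f$ is a Latt\`es map and $C$ is the image of a translate of an
elliptic curve. Write $\hT$ for the fibered Green current on $S\times\p^2$.

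\begin{theorem}\label{tm:curves}
Let $f$ be a family of endomorphisms of $\p^2$ over a base $S$ of dimension
$m\ge1$ and let $\Y\subset S\times\p^2$ be a flat family of curves, both defined
over $\Qb$. Let $T_\Y$ be the push-forward of $\hT^2\wedge[\Y]$ to $S$. Assume
that $Y_\eta$ is irreducible and not weakly special, and that $T_\Y^m\ne0$.
Then, for any ample height $h_S$, there is $\varepsilon>0$ such that
$\hh_{f_t}(Y_t)\ge\varepsilon\max\{1,h_S(t)\}$ on a dense Zariski open subset of
$S$.
\end{theorem}

For $m=1$, the condition $T_\Y\neq0$ means $\hh_{f_\eta}(Y_\eta)>0$ \cite{GV2}.
For example, suppose that a component of the critical curve has positive height
and iterates of unbounded degree. Then the family has finitely many
post-critically finite members over $\Qb$. We do not treat $\p^N$ for $N\ge3$,
nor the case $T_\Y^m=0$.

\medskip

The proof applies the equidistribution theorem of Yuan and Zhang \cite{YZ} on
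$\Y$ and on the whole family. At a transcendental parameter, this produces a
current $\Xi$ made of holomorphic discs such that $\Xi\wedge T=T\wedge T$, where
$T$ is the Green current (Proposition~\ref{prop:current}). Such a current forces
the map to be a Latt\`es map or to preserve an algebraic web. If the web is a
pencil of lines, a third use of equidistribution forces a second web
(Theorem~\ref{tm:rigidity}). The classification of Favre and Pereira \cite{FP}
and a theorem of Levin \cite{Lev} then reduce the problem to algebraic groups.

Several ideas come from earlier work. The discs are constructed as in
\cite{BLS,Duj,Dinh}. Passing from parameters to local symmetries is the strategy
of Ji and Xie \cite{JX} in dimension one. Product structures for $T\wedge T$ and
their link with foliations are studied in \cite{DTaf,DTap,Tap}, and Siu's theorem
is used to prove algebraicity in \cite{DFG}. The rescaling argument in
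\S\ref{sec:fast} is modeled on Levin's, and is a simple form of the drift of
Benoist and Quint \cite{BQ}.

\section{Small points and woven currents}

\subsection{Admissible currents}

In this section $X$ is $\p^2$ or $\p^1\times\p^1$. In the second case, an
endomorphism of degree $d$ means a product of two rational maps of degree $d$.
Let $f$ be a complex endomorphism of degree $d\geq2$, let $\omega$ be the
Fubini--Study form, and put $T=\lim d^{-n}(f^n)^*\omega$ and $\mu=T\wedge T$.
The local potentials converge uniformly. We often use that the wedge product with
a current having continuous potentials is weakly continuous on positive closed
currents.

Let $Q=D_1\times D_2\subset\C^2$ be a product of squares. A current on $Q$ is
\emph{uniformly woven} if it has the form $\int[\ell]\,d\tau(\ell)$, where
$\tau$ is a finite measure on a compact family of graphs of meromorphic
functions over a neighborhood of $\overline{D_1}$ or of $\overline{D_2}$.

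A positive closed $(1,1)$-current $\Xi$ on $X$ is \emph{admissible} if
$\Xi\wedge T=\mu$ and if the following data exist for a sequence
$\epsilon\to0$: finitely many disjoint sets $Q$ as above, open sets
$Q'\Subset Q$, and positive closed currents $U_1,U_2,R\le\Xi$ on each $Q$, with
$U_1,U_2$ uniformly woven, such that
\[\Xi\le U_1+U_2+R,\qquad \mu\Big(X\setminus\bigcup Q'\Big)<\epsilon,\qquad
\sum_Q\int_{\overline{Q'}}R\wedge T<\epsilon .\]
We call the $U_i$ the \emph{pieces} of $\Xi$, and their graphs $\ell$ the
\emph{leaves} of $\Xi$.

A \emph{factor} of $f$ is a map $\rho:X\dashrightarrow\p^1$ with
$\rho\circ f=g\circ\rho$, which is a coordinate projection of $\p^1\times\p^1$
or a linear projection of $\p^2$ from a point $o$. Such a point $o$ is totally
invariant and lies outside the support of $T$. Put $T_\rho=\rho^*\mu_g$, where
$\mu_g$ is the equilibrium measure of $g$. We say that $\Xi$ is
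\emph{proportional to $\rho$} if there is $c>0$ such that, away from $o$,
\[T_\rho\wedge\Xi=c\,\mu\qquad\text{and}\qquad
T_\rho\wedge[\ell]=c\,T\wedge[\ell]\ \text{ for almost every leaf }\ell .\]

\subsection{From small points to an admissible current}

We use the following results of \cite[\S\S5.3, 5.4, 6.1]{YZ}, for varieties over
a number field embedded in $\C$. The canonical heights of a family come from a
nef adelic line bundle $\bar L$ on $S\times X$ with curvature $\hT$. Let $\bar H$
be a nef adelic line bundle on a quasi-projective variety $V$ of dimension $n$,
with $c_1(\bar H)^n\ne0$ on $V(\C)$. Then $h_{\bar H}\ge\varepsilon h_V-C$ on a
dense Zariski open set, for any ample height $h_V$. Moreover, the Galois orbits
of a generic sequence which is \emph{small} for $\bar H$, meaning
$h_{\bar H}\to0$, equidistribute to a positive multiple of $c_1(\bar H)^n$.
Applying this to all positive combinations of several bundles gives:
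\begin{itemize}
\item[(E)] Suppose that a generic sequence is small for nef bundles
$\bar H_1,\dots,\bar H_r$, and that some product of $n$ of the currents
$c_1(\bar H_i)$ is nonzero. Then the Galois orbits converge to a nonzero measure,
of which every such product is a multiple.
\end{itemize}

Consider the following data over a number field: a family $f$ of endomorphisms of
$X$ over $S$, an irreducible subvariety $\Y\subsetneq S\times X$ dominating $S$,
a dominant morphism $S\to W$ such that the general fibers $\Y_w$ of $\Y\to W$ are
curves, and nef adelic line bundles $\bar M$ on $S$ and $\bar N$ on $W$. Put
\[m_S=c_1(\bar M)^{\dim S},\qquad m_W=c_1(\bar N)^{\dim W},\qquad
\Sigma=\int[\Y_w]\,dm_W(w).\]
The measures $m_S$ and $m_W$ give no mass to proper subvarieties. We also fix a
finite, possibly empty, set of factors $\rho$ of the family, with fibered
currents $\hT_\rho$.

\begin{proposition}\label{prop:current}
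Assume that $\bigcup_nf^n(\Y)$ is Zariski dense, and that $\Y$ contains a generic
sequence which is small for $\bar L$, $\bar M$ and $\bar N$. Assume that $m_S$,
$\hT\wedge\Sigma$ and all $\hT_\rho\wedge\Sigma$ are nonzero. Then there is
$t\in S(\C)$, lying in no proper subvariety defined over $\Qb$, such that $f_t$
has an admissible current proportional to each $\rho$.
\end{proposition}

\begin{proof}
\emph{Equidistribution.} Let $(y_j)$ be the small sequence. It is also small for
the factors, since $\hh_{g_t}\circ\rho\le\hh_{f_t}$. By (E), its Galois orbits
converge to a multiple $m_\Y$ of $\hT\wedge\Sigma$, and
$\hT_\rho\wedge\Sigma=c_\rho\hT\wedge\Sigma$ away from $S\times\{o\}$, with
$c_\rho>0$.

Enumerate the proper subvarieties $Z_1,Z_2,\dots$ of $S\times X$ over $\Qb$.
Choose $n_i\to\infty$ with $f^{n_i}(\Y)\not\subset Z_1\cup\dots\cup Z_i$. If $j_i$
grows fast enough, the sequence $f^{n_i}(y_{j_i})$ is generic and small for
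$\bar L$ and $\bar M$, and its Galois orbits are asymptotic to $f^{n_i}_*m_\Y$.
By (E) on $S\times X$, the measures $f^{n_i}_*m_\Y$ converge to a positive
multiple of $\hT^2\wedge m_S=\int\mu_t\,dm_S(t)$.

\emph{The limit current.} From now on $n$ runs through a subsequence of $(n_i)$.
The currents $\Sigma_n=d^{-n}f^n_*\Sigma$ have locally bounded mass, so we may
assume that they converge to a current $\Xi$. It vanishes against forms coming
from $S$. Hence it is an integral of positive closed currents $\Xi_t$ on the
fibers. Since $\hT\wedge\Sigma_n=f^n_*(\hT\wedge\Sigma)$, after scaling $m_S$ we
get
\[\Xi=\int\Xi_t\,dm_S(t),\qquad \Xi_t\wedge T_t=\mu_t
\quad\text{for almost every }t.\]
In the same way $\Xi_t\wedge T_{\rho,t}=c_\rho\mu_t$ away from $o$.

\emph{The leaves.} Fix an open set $S'\Subset S(\C)$ with $m_S(S')>0$ and a
projective closure $\bar S$ of $S$. Only the $w$ in a compact set matter. For
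general $w$, let $C_w$ be the smooth compact model of $\Y_w$. In affine
coordinates on $X$, the map $f^n$ gives
$(t,z_1,z_2):C_w\to\bar S\times\p^1\times\p^1$. The genus of $C_w$ is bounded, and
this map has degree $O(d^n)$. So each nonconstant $z_i$ has $O(d^n)$ critical
points.

Cut a large square of $\C$ into squares $D$ of side $r$, and let $D^*$ be the
concentric square of side $3r$. A component of $z_i^{-1}(D^*)$ is a \emph{good
disc} if $z_i$ is injective on it and its image has less than half the area of a
line, for a fixed projective embedding. By the Brody--Zalcman lemma, the good
discs over $D^*$ form a normal family of graphs. A component of degree $e\ge2$
contains at least $e/2$ critical points, and the squares $D^*$ overlap at most
nine times. Hence the components that are not good have total degree $O(d^n)$,
summed over all $D$, uniformly in $r$.

Let $Q=D_1\times D_2$. On $S'\times Q$, let $U_{i,n}$ be the part of $\Sigma_n$
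given by the good discs for $z_i$ over $D_i^*$. Let $R_n$ be the part given by
the components of $(z_1,z_2)^{-1}(Q)$ contained in no such disc. Then
$\Sigma_n\le U_{1,n}+U_{2,n}+R_n$, and the currents $R_n$ have total area
$O(r^2)$ in the coordinates $z_1,z_2$.

Pass to the limit along a subsequence. Almost every limit disc lies in a fiber,
so the limits disintegrate into currents $U_{1,t},U_{2,t},R_t\le\Xi_t$, with
$U_{i,t}$ uniformly woven. The identity $\hT_\rho=c_\rho\hT$ holds on almost
every good disc, and passes to the limit discs.

Let $Q'$ be concentric with $Q$, of side $(1-\epsilon)r$. Let $\varphi$ be a
cutoff function on $Q$, equal to $1$ on $\overline{Q'}$, with
$dd^c\varphi=O((\epsilon r)^{-2})$. Let $G_t$ be a potential of $T_t$ on $\C^2$,
continuous in $(t,z)$, and let $x_Q\in Q$. Then
\[\int\varphi\,R_t\wedge T_t=\int(G_t-G_t(x_Q))\,dd^c\varphi\wedge R_t .\]
The sum over $Q$, integrated over $S'$, tends to $0$ with $r$ by uniform
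continuity. Taking the large square large enough and translating the grid, we can
also make $\int_{S'}\mu_t(X\setminus\bigcup Q')\,dm_S=O(\epsilon)$. A diagonal
extraction along $\epsilon=4^{-j}$ and the Borel--Cantelli lemma show that $\Xi_t$
is admissible for almost every $t\in S'$.
\end{proof}

\section{Rescaling along the equilibrium measure}

In this section and the next, $f$ is a complex endomorphism of $\p^2$ and
$J=\operatorname{supp}\mu$. The measure $\mu$ is mixing and satisfies
$f^*\mu=d^2\mu$. It integrates quasi-plurisubharmonic functions and gives no mass
to complex curves. It is the unique measure of maximal entropy $2\log d$, and its
Lyapunov exponents satisfy $\chi_1\ge\chi_2>0$, see \cite{DS}. If $\mu$ is
absolutely continuous, then $f$ is a Latt\`es map \cite{BeD}.

\subsection{Normal forms}

Let $(\hat f,\hat\mu)$ be the natural extension of $(f,\mu)$. Its points are the
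\emph{pasts} $\hx=(x_{-n})_{n\ge0}$, and we put $\hx_{-n}=\hat f^{-n}(\hx)$. The
conditional measure $\hat\mu_{x_0}$ gives mass $d^{-2n}$ to each value of
$x_{-n}$. Let $\gamma_n$ be the inverse branch of $f^n$ sending $x_0$ to $x_{-n}$.

We use the normal forms of \cite{BDM}, see also \cite[\S2.2]{DTap}. Fix a small
$\epsilon_0>0$. For almost every $\hx$ there is a $C$-bi-Lipschitz holomorphic
chart $\xi_\hx=(z,w)$ on a ball $B(x_0,4r)$, centered at $x_0$. These data are
measurable, and $r$ and $C$ change by a factor at most $e^{\epsilon_0}$ under
$\hat f$. The branches $\gamma_n$ are defined on this ball, and
$\xi_{\hx_{-n}}\circ\gamma_n=N_n\circ\xi_\hx$ for large $n$, where $N_n$ is a
cocycle of the following form.
\begin{itemize}
\item If $\chi_1=\chi_2$, then $N_n$ is linear, with singular values
$e^{-n(\chi_1+O(\epsilon_0))}$.
\item If $\chi_1>\chi_2$, then $N_n(z,w)=(\beta_nz,\alpha_nw+c_nz^k)$ with
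$k=\lfloor\chi_1/\chi_2\rfloor$. Here $|\alpha_n|=e^{-n(\chi_1+O(\epsilon_0))}$,
$|\beta_n|=e^{-n(\chi_2+O(\epsilon_0))}$ and
$|c_n|\le e^{-n(\chi_1+O(\epsilon_0))}$. Also $c_n=0$ unless $\chi_1=k\chi_2$.
\end{itemize}

Put $B=B(x_0,r)$ and $\Phi_n=\xi_{\hx_{-n}}^{-1}\circ N_n$. The map $\Phi_n$ is
defined on any given compact subset of $\C^2$ for large $n$.

A \emph{box} is a pair $(B,\Omega)$, where $\Omega$ is a set of pasts of a
typical point $x_0$, of positive measure, on which $r$ and all the constants are
uniform. The map $(y,\hx)\mapsto(\gamma_n(y))_n$ sends $\mu\otimes\hat\mu_{x_0}$
on $B\times\Omega$ to a restriction of $\hat\mu$. By mixing, for every bounded
measurable $\vartheta$,
\begin{equation}\label{eq:mix}
\int_\Omega\int_B\vartheta\circ\gamma_n\,d\mu\,d\hat\mu_{x_0}\longrightarrow
\mu(B)\,\hat\mu_{x_0}(\Omega)\int\vartheta\,d\mu .
\end{equation}
Distinct inverse branches on concentric balls have disjoint images. So for every
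positive measure $\sigma$, every compact $K\subset\C^2$ and large $n$,
\begin{equation}\label{eq:disjoint}
\int d^{2n}\sigma(\gamma_nB)\,d\hat\mu\le\|\sigma\|,\qquad
\int_\Omega d^{2n}\sigma(\Phi_nK)\,d\hat\mu_{x_0}\le C_K\|\sigma\| .
\end{equation}
For the second inequality, fix $j$ with
$\Phi_j(K)\subset B(x_{-j},re^{-j\epsilon_0})$ and sum over the values of
$x_{-j}$.

When $\chi_1>\chi_2$, the $z$-axis is tangent to the \emph{slow} Oseledets line
$E_2(x_0)$, which depends only on $x_0$. The \emph{fast} line is
$E_1(\hx)=\ker dz$. The level curves of $z$ are the curves contracted by
$\gamma_n$ at rate $\chi_1$. By Fubini's theorem, for almost every $\hx$ and
$\mu$-almost every $y\in B$, the line $\ker dz$ at $y$ is the fast line of
$(\gamma_n(y))_n$. In particular it differs from $E_2(y)$.

\subsection{An algebraicity criterion}

A \emph{web} is an algebraic surface in $\p(T\p^2)$ whose components all dominate
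$\p^2$. It is \emph{invariant} if $Df$ maps it to itself. An \emph{invariant
field} is a measurable family of nonempty finite sets $E(x)\subset\p(T_x\p^2)$
with $Df(E(x))=E(f(x))$ almost everywhere. We call $E$ \emph{algebraic} if some
invariant web meets $E(x)$ for all $x$ in a set of positive measure.

\begin{lemma}\label{lm:alg}
If a holomorphic foliation of an open set is tangent to an invariant field $E$ on
a set of positive measure, then $E$ is algebraic.
\end{lemma}

\begin{proof}
Let the foliation $\mathcal F$ be given by a vector field $v$ on a ball $O$, and
be tangent to $E$ on a compact set $A\subset O$ with $\mu(A)>0$. Take a box with
$B\Subset\C^2$. By \eqref{eq:mix}, there is $c>0$ such that, for large $n$, at
least $cd^{2n}$ branches $\gamma_n:B\to O$ satisfy $\mu(\gamma_n^{-1}A)\ge c$. For
these, $\gamma_n^*\mathcal F$ is tangent to $E$ on a set of measure at least $c$.
The cardinality of $E$ is constant, and two distinct foliations are tangent on a
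null set. So only finitely many foliations of $B$ have this property. One of them,
$\mathcal F'$, equals $\gamma_n^*\mathcal F$ for at least $c'd^{2n}$ branches, for
infinitely many $n$.

Let $s_n:O\dashrightarrow\p^1$ be the slope of $Df^n(v)$ in affine coordinates.
Differentiating a homogeneous lift of $f^n$ gives $s_n=p_n/q_n$ with $p_n,q_n$
holomorphic. The function $\log\|(p_n,q_n)\|$ is at most $Cd^n$ on compact sets,
and at least $-Cd^n$ at the points $\gamma_n(x_0)$. So $s_n^*\omega_{\p^1}$ has
local mass $O(d^n)$.

Put $F_n=(f^n,s_n)$ and $\varpi=\omega+\omega_{\p^1}$ on $\p^2\times\p^1$. Then
$F_n^*\varpi$ has local mass $O(d^n)$. Since $\omega_{\p^1}^2=0$, the
Chern--Levine--Nirenberg inequality shows that $F_n^*\varpi^2$ has local mass
$O(d^{2n})$. Let $\varphi$ be a cutoff function on $O$ equal to $1$ near $A$. The
positive currents $\Theta_n=d^{-2n}(F_n)_*\varphi$ have bounded mass, and the
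Cauchy--Schwarz inequality gives $d\Theta_n=O(d^{-n/2})$.

A limit of the $\Theta_n$ along our subsequence is therefore closed. It dominates
$c'$ times the graph of the slope of $\mathcal F'$. By Siu's theorem, this graph
lies in an irreducible algebraic surface $\mathcal W\subset\p(T\p^2)$. The finite
measure $\int\sum_{e\in E(x)}\delta_e\,d\mu(x)$ is $Df$-invariant, charges
$\mathcal W$, and charges no curve. By Poincar\'e recurrence $\mathcal W$ is
periodic, and its orbit is the required web.
\end{proof}

\subsection{Rescaling an admissible current}

Let $\Xi$ be admissible. It has mass $1$, so $\Xi=T+dd^cu$.

\begin{lemma}\label{lm:potential}
After adding a constant to $u$, we have $uT=0$ and $u\le0$.
\end{lemma}

\begin{proof}
Let $u'=\max(u,c)$ with $c\in\R$. Since $\Xi\wedge T=T\wedge T$, Demailly's
inequality for maxima gives $(T+dd^cu')\wedge T\ge\mu$. The masses agree, so
$dd^cu'\wedge T=0$. Integration by parts gives $du'\wedge d^cu'\wedge T=0$.

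Let $v=u'-\int u'\,T\wedge\omega$. The currents $vT$ and $v^2T$ are closed, and
$vT=dd^c\varphi$ for some $\varphi$. This function is bounded because
$-CT\le dd^c\varphi\le CT$. Hence
\[\int v^2\,T\wedge\omega=\int v^2\,T\wedge T=\int v\,dd^c\varphi\wedge T
=\int\varphi\,dd^cv\wedge T=0 .\]
This holds for every $c$, so $u$ equals a single constant almost everywhere for
both $T\wedge\omega$ and $\mu$. Make this constant $0$. The domination principle
then gives $u\le0$ everywhere.
\end{proof}

On $B(x_0,4r)$ put $u_n=d^nu\circ\gamma_n$ and
$\Xi_n=d^n\gamma_n^*\Xi=T+dd^cu_n$. We have $u_n\le0$ and $u_nT=0$. So $(u_n)$ is
relatively compact in $L^1_{\rm loc}$, and the $\Xi_n$ have locally bounded mass.
Every limit $\Xi_\infty=T+dd^cu_\infty$ satisfies
\begin{equation}\label{eq:limits}
u_\infty T=0,\qquad\Xi_\infty\wedge T=\mu,\qquad
\Xi_\infty\wedge T_\rho=c\,\mu\ \text{ if $\Xi$ is proportional to }\rho .
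\end{equation}

A piece $U=\int[\ell]\,d\tau$ defines a measure
$m_U=\int\delta_\ell\otimes(T\wedge[\ell])\,d\tau$ on pairs $(\ell,x)$. We say
that $\Xi$ is \emph{transverse} to a measurable line field $E$ if
$\{T_x\ell=E(x)\}$ is $m_U$-null for every piece $U$.

\begin{lemma}\label{lm:directed}
Let $\Xi$ be transverse to $E$. Let $A_n$ be sets of pasts with
$\limsup\hat\mu(A_n)=c$, and let $\pi$ be a nonzero linear form in $\xi_\hx$,
measurable in $\hx$. Assume the following for every $\delta>0$ and almost every
$\hx$. As $n\to\infty$ with $\hx\in A_n$, the directions at angle at least
$\delta$ from $E(x_{-n})$, pulled back by $\gamma_n$, tend to $\ker d\pi$
uniformly on $B$.

Then, for $\hx$ in a set of measure at least $c$, some limit $\Xi_\infty$ equals
$\pi^*\nu$ near $x_0$, where $\nu$ is a positive measure near $0\in\C$.
\end{lemma}

\begin{proof}
Put $I_n=\int_B\Xi_n\wedge i\,d\pi\wedge d\bar\pi$. It suffices to show that
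$1_{A_n}I_n\to0$ in probability. Indeed, it then tends to $0$ almost surely along
a subsequence with $\hat\mu(A_n)\to c$. For $\hx$ in infinitely many of these
$A_n$, a limit $\Xi_\infty$ is closed and annihilates $d\pi\wedge d\bar\pi$, so it
has the stated form.

Take the data of admissibility for some $\epsilon$. Choose a compact set
$K\subset\bigcup Q'$ with $\mu(K)>1-2\epsilon$ on which $E$ is continuous. Let
$Z_\delta$ be the closed set of pairs $(\ell,x)$, with $x\in\overline{Q'}$, such
that $(x,T_x\ell)$ is within $2\delta$ of the graph of $E|_K$. By transversality,
$\sum_Um_U(Z_\delta)<\epsilon$ for small $\delta$.

Put $\omega_n=d^{-n}(f^n)^*\omega$, and define $m_{U,n}$ like $m_U$, with
$\omega_n$ in place of $T$. Let $\sigma_n$ be the sum of the measures
$R\wedge\omega_n|_{\overline{Q'}}$ and of the projections of the
$m_{U,n}|_{Z_\delta}$. By weak convergence, $\|\sigma_n\|<2\epsilon$ for large
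$n$. We have $\Xi_n\wedge\omega=d^{2n}\gamma_n^*(\Xi\wedge\omega_n)$. So for
$\hx\in A_n$ with $x_{-n}\in K$,
\[I_n\le C(\hx)\,d^{2n}\sigma_n(\gamma_nB)+o(1)\,\|\Xi_n\|_B .\]
We conclude by \eqref{eq:disjoint}, letting $\epsilon\to0$.
\end{proof}

\section{Rigidity of admissible currents}

\begin{theorem}\label{tm:rigidity}
Let $f$ be an endomorphism of $\p^2$ with an admissible current $\Xi$.
\begin{enumerate}
\item The map $f$ is a Latt\`es map or has an invariant web.
\item If $\Xi$ is proportional to a factor $\rho$, then $f$ has an invariant web
other than the pencil of fibers of $\rho$.
\end{enumerate}
\end{theorem}

In case (2), let $V$ be the line field tangent to the fibers of $\rho$. By
proportionality, almost every leaf that carries mass for $T$ lies in no fiber, and
so is tangent to $V$ only at isolated points. Thus $\Xi$ is transverse to $V$.

\subsection{Equal Lyapunov exponents}

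\begin{proposition}\label{prop:equal}
Theorem~\ref{tm:rigidity} holds when $\chi_1=\chi_2$.
\end{proposition}

\begin{proof}
The linear map $N_n$ distorts angles by at most $e^{O(n\epsilon_0)}$, and
$\gamma_n(B)$ is exponentially small. This gives the following.
\begin{itemize}
\item[($*$)] A line field on a subset of $\gamma_n(B)$ with Lipschitz constant
$O(e^{n\epsilon_0})$ pulls back to a field whose oscillation in the chart
$\xi_\hx$ tends to $0$.
\end{itemize}
In particular, in case (2), $V$ is constant in the charts $\xi_\hx$.

Let $e$ be the tangent field of a pencil of lines, different from $V$, and put
$e_n(\hx)=Df^n(e(x_{-n}))$. A weak limit of the averages
$\frac1N\sum_{n<N}\delta_{e_n(\hx)}$ over $\hat\mu$ is a $Df$-invariant family of
probability measures $\kappa_\hx$ on $\p(T_{x_0}\p^2)$. We apply the invariance
principle \cite{Led,AV}: for a $\log$-integrable cocycle depending only on $x_0$
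and having equal exponents, any such family depends only on $x_0$. Apply ($*$) to
$e$ in a box. It shows that, for almost every $\hx$, the measure $\kappa_y$ read in
the chart $\xi_\hx$ is the same for $\mu$-almost every $y\in B$.

If $\kappa$ has atoms, those of mass above a small constant form an invariant
field, which is algebraic by Lemma~\ref{lm:alg}. If $\kappa$ has a nonzero diffuse
part, the conformal barycenter of that part is an invariant conformal class $H_x$
of Hermitian metrics. This class is almost everywhere constant in the charts
$\xi_\hx$.

\emph{Proof of (2).} If $\kappa\ne\delta_V$, apply Lemma~\ref{lm:alg} to atoms
other than $V$, or to the line $H$-orthogonal to $V$. Suppose then that
$\kappa=\delta_V$, so that $e_n\to V$ in probability along a subsequence.

Take frames whose second vector spans $V$. Then $Df^n$ acts on slopes by an affine
map. The logarithm of its dilation is a Birkhoff sum of
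$2\log\|Df|_V\|-\log|\operatorname{Jac}f|$. This function has mean zero and is a
difference of quasi-plurisubharmonic functions. By \cite{DNS}, it is an $L^2$
coboundary or satisfies the central limit theorem. In both cases the dilation is
bounded above on sets of pasts whose measure is bounded below.

Shrinking these sets slightly, we obtain sets $A_n$ on which $e_n\to V$, the
charts at times $0$ and $-n$ have uniform constants, and $e(x_{-n})$ has bounded
slope. On $A_n$, all bounded slopes are sent to infinity. By
Lemma~\ref{lm:directed} with $E=V$, some $\Xi_\infty$ is an average of fibers of
$\rho$. Then $\Xi_\infty\wedge T_\rho=0$, contradicting \eqref{eq:limits}.

\emph{Proof of (1).} We may assume that $\kappa$ is diffuse. Suppose first that
$\mu$ charges a real-analytic submanifold $M$ of dimension less than $4$, and take
this dimension minimal. By ergodicity, the images of $M$ under local branches of
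$f^{-n}\circ f^m$ cover almost every point. By minimality, two of these manifolds
have the same germ at almost every common point. So $T_xM$ is a well-defined
invariant family of real subspaces.

Since $\mu$ charges no complex curve, either $\dim M=3$, or $T_xM$ is a totally
real plane. In the first case let $E(x)$ be the complex line in $T_xM$. In the
second, let $E(x)$ be the two isotropic lines of the complexification of
$\re H_x|_{T_xM}$. Then $E$ is an invariant field with a Lipschitz branch on a set
$A$ of positive measure. By \eqref{eq:mix}, some past satisfies
$\mu(B\cap\gamma_n^{-1}A)\ge c>0$ for infinitely many $n$. By ($*$) and
compactness, a single direction in the chart $\xi_\hx$ belongs to $E$ on a set of
measure at least $c$. So $E$ is algebraic.

Suppose now that $\mu$ charges no proper real-analytic subset. Take a box, and
identify $B$ with an open subset of $\C^2$ by a chart in which $H$ is standard. For
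any inverse branch $\gamma:B\to B$ we have $D\gamma\in\C^*\mathrm U(2)$ almost
everywhere, hence on all of $B$. A holomorphic map to $\mathrm{PU}(2)$ is constant,
and it follows that $\gamma$ is an affine similarity.

By \eqref{eq:mix}, for large $n$ there are at least $cd^{2n}$ such branches of
$f^{-n}$, all contracting. Fix one of them, $N^{-1}$, a branch of $f^{-m}$, and
take its fixed point as the origin. The inclusion $B\to\p^2$ extends to
$\Psi:\C^2\to\p^2$ with $f^m\circ\Psi=\Psi\circ N$.

Let $\Gamma$ be the group of complex similarities preserving $\Psi$. It is
discrete. It consists of isometries, since a contraction in $\Gamma$ would make
$\Psi$ constant. By Bieberbach's theorem, $\Gamma$ acts cocompactly on a real
affine subspace $V_0$. For each branch $\gamma:B\to B$ of $f^{-mn}$ we have
$N^n\circ\gamma\in\Gamma$. So the sets $\gamma(B)$, of total measure at least
$c\mu(B)$, lie within $o(1)$ of $N^{-n}V_0$. A limit of these subspaces has
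positive measure, so $V_0=\C^2$.

The translations in $\Gamma$ therefore form a lattice $\Lambda$ with
$N\Lambda\subset\Lambda$, and $\Psi$ factors through $\C^2/\Lambda$. Then $\mu$ is
the image of Haar measure, and $f$ is a Latt\`es map.
\end{proof}

\subsection{Leaves tangent to the slow direction}

\begin{proposition}\label{prop:slow}
If $\chi_1>\chi_2$ and $\Xi$ is not transverse to $E_2$, then $E_2$ is algebraic.
\end{proposition}

\begin{proof}
Choose a piece $U=\int[\ell]\,d\tau$ on $Q$, and a compact subset of $Q$ over
which the pairs with $T_x\ell=E_2(x)$ have positive mass. Since
$U\wedge T\le\mu$, these pairs project to a measure $\vartheta\mu$ with
$0\le\vartheta\le1$.

Let $\sigma$ be the measure that counts the transverse intersection points of
$\ell$ and $\ell'$ in $Q$, integrated against $\tau\otimes\tau$. We claim that it
has mass at most $1$. Average $h_*\Xi$ over automorphisms $h$ near the identity,
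with a smooth law. The result is a smooth form whose product with $\Xi$ has mass
$1$. Transverse intersections persist under $h$, so Fatou's lemma gives the claim.
Let $\sigma_n$ be the part of $\sigma$ coming from intersections of angle at most
$1/n$. Then $\|\sigma_n\|\to0$.

Take a box. By \eqref{eq:disjoint}, along a sparse sequence of integers,
$d^{2n}\sigma_n(\Phi_nK)\to0$ almost surely for every compact $K$. Together with
\eqref{eq:mix}, this gives a typical past and a subsequence such that
\begin{equation}\label{eq:cross}
\int_B\vartheta\circ\gamma_n\,d\mu\ge c>0,\qquad
d^{2n}\sigma_n(\Phi_nK)\to0\ \text{ for all compact }K .
\end{equation}

Pull back by $\Phi_n$ the leaves meeting $\gamma_n(B)$, and give them the measure
$d^n\tau$. Its mass is bounded, since that of $\Xi_n$ is. Choose a compact set
$A\subset B$ with $\mu(B\setminus A)<c/2$ on which the slope $dw/dz$ of $E_2$ is
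finite and continuous. The pairs tangent to $E_2$ at a point of $A$ have mass at
least $c/2$.

In the chart $\xi_{\hx_{-n}}$, a leaf in such a pair is a bounded graph
$w=\varphi(z)$ over a disc of radius $e^{-O(n\epsilon_0)}$. Its pull-back is
$w=\alpha_n^{-1}(\varphi(\beta_nz)-c_nz^k)$. Since $(k+1)\chi_2>\chi_1$, this
equals $P(z)+o(1)$ on every compact subset of $\C$, for a polynomial $P$ of degree
at most $k$.

As $\|P\|\to\infty$, the part of the graph in $B$ where the slope is bounded
shrinks to at most $k$ points. Its mass for $T$ then tends to $0$, because the
graphs have bounded area and $T$ has continuous potentials. So we can keep only
the leaves with $\|P\|\le C$ and lose at most $c/4$. In the limit we obtain a
measure $\tau_\infty$ on polynomials with
$\int T\wedge[w=P(z)]\,d\tau_\infty\le\mu$, for which the pairs tangent to $E_2$
have positive mass.

Suppose that $P-P'$ has a simple root, with $P,P'$ in the support of
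$\tau_\infty$. The approximating leaves then cross transversally in a fixed compact
set, with bounded slopes. Their images under $\Phi_n$ cross at an exponentially
small angle. This contradicts \eqref{eq:cross}.

Let $Z$ be a component of the Zariski closure of the support, chosen so that the
tangent pairs over $Z$ have positive mass. It is not a point, since $\mu$ charges
no curve. For general $(P,P')\in Z^2$, each root $\zeta(P,P')$ of $P-P'$ is
multiple. Differentiating $(P-P')(\zeta)=0$ gives $\dot P(\zeta)=0$ for every
tangent vector $\dot P$ to $Z$ at $P$. So $\zeta$ is locally independent of $P'$,
and by symmetry of $P$. Therefore $Z$ is a line $\{P_0+sP_1\}$. The level curves of
$(w-P_0)/P_1$ are tangent to $E_2$ on a set of positive measure, and
Lemma~\ref{lm:alg} applies.
\end{proof}

\subsection{Leaves transverse to the slow direction}\label{sec:fast}

A \emph{splitting} on an open set is a holomorphic submersion $\pi$ to $\C$,
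together with a measure $\nu$, such that $\mu=T\wedge\pi^*\nu$. It is \emph{flat}
if $\nu$ is locally invariant under the translations along a real line.

\begin{lemma}\label{lm:closed}
Let $(\pi_n,\nu_n)$ be splittings with $\pi_n$ converging locally uniformly to a
submersion $\pi$. Near every $s$ with $T\wedge[\pi=s]\ne0$, the measures $\nu_n$
converge to the unique $\nu$ such that $\mu=T\wedge\pi^*\nu$.
\end{lemma}

\begin{proof}
For a test function $\varphi$ we have $(\pi_n)_*(\varphi\mu)=a_n\nu_n$, where
$a_n(s)=\int\varphi\,T\wedge[\pi_n=s]$. The functions $a_n$ converge locally
uniformly, and the limit is positive at $s$ for a suitable $\varphi$.
\end{proof}

Assume now that $\chi_1>\chi_2$ and that $\Xi$ is transverse to $E_2$. By the form
of $N_n$, Lemma~\ref{lm:directed} applies with $\pi=z$ and $\hat\mu(A_n)=1$. So for
almost every $\hx$ there is a limit $u_\hx$ such that, near $x_0$,
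\begin{equation}\label{eq:split}
T+dd^cu_\hx=z^*\nu_\hx,\qquad u_\hx T=0,\qquad\mu=T\wedge z^*\nu_\hx .
\end{equation}
By the last identity, almost every point lies in the support of the slice of $T$
by its own level curve. By Fubini's theorem and ergodicity,
$x_0\in\operatorname{supp}(T\wedge[z=0])$ for almost every $\hx$.

\begin{proposition}\label{prop:fast}
If $E_1(\hx)$ depends only on $x_0$, then $E_1$ is algebraic. Otherwise $E_2$ is
algebraic, and almost every $\nu_\hx$ is, near $0$, a multiple of arc length on a
line through $0$.
\end{proposition}

\begin{proof}
The first assertion is Lemma~\ref{lm:alg}. For the second, fix typical pasts
$\hx,\hx'$ of the same point $x_0$ with $E_1(\hx)\ne E_1(\hx')$. Write $z_1,z_2$
for their coordinates $z$.

\emph{Step 1: some flat splitting is transverse to $E_2$ on a set of positive
measure.} By Lusin's theorem and recurrence, there are large $m$ for which
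$\xi_{\hx_{-m}}$ is as close as we like to $\xi_\hx$. In the chart $\xi_\hx$ we
then have $D\gamma_m=\beta_m(\operatorname{diag}(1,0)+o(1))$ on $B$. So $\gamma_m$
contracts $B$ to a fixed point $p\in J$ near $x_0$. The eigenvalues of $Df^m(p)$
satisfy $|\alpha|>|\beta|>1$, and the eigenlines are close to the axes. In
particular, $\ker dz_2$ is not an eigenline at $p$.

The Poincar\'e--Dulac theorem gives a map $\Psi:\C^2\to\p^2$ with discrete fibers,
invertible near $0$, with $\Psi(0)=p$ and $f^m\circ\Psi=\Psi\circ N$. Here
\[N^{-n}(Z,W)=\big(\beta^{-n}Z,\ \alpha^{-n}(W-nbZ^j)\big),\qquad j\ge2,\]
and $b=0$ unless $\alpha=\beta^j$. We pull $T$ and $\mu$ back to $\C^2$. An entire
curve on which $T$ vanishes is constant. So every line $\{Z=s\}$ carries mass for
$T$.

After a change of coordinate on the target, the splitting $z_2$ becomes
$\pi=Z+Wh(Z,W)$ with $h(0)\ne0$. Put $\theta_n=h(0)(\beta/\alpha)^n$. The maps
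\[\pi_n=\beta^n\pi\circ N^{-n}=Z+\theta_n(W-nbZ^j)(1+o(1))\]
define splittings $(\pi_n,\nu_n)$ on larger and larger balls. By
Lemma~\ref{lm:closed}, $\mu=T\wedge Z^*\nu$ on $\C^2$. By uniqueness,
$\nu=d^m\beta_*\nu$.

Choose integers $k_n$ and a subsequence such that
$\beta^{k_n}\theta_n\to\theta\ne0$. Put $m_0=T\wedge[Z=0]$. For nonnegative test
functions $\varphi,\psi$ on $\C$, consider
\[I_n=d^{mk_n}\int_{|Z|\le1}\varphi(W)\,\psi(\beta^{k_n}\pi_n)\,d\mu .\]
On the support of the integrand $Z=O(n\theta_n)$, so $nZ^j\to0$. Using the
splitting $(Z,\nu)$ and the variable $s=\beta^{k_n}Z$, we get
\[I_n\longrightarrow\int\varphi(W)\Big(\int\psi(s+\theta W)\,d\nu(s)\Big)dm_0(W).\]
Using $(\pi_n,\nu_n)$ instead, we get
$I_n=\big(\int\varphi\,dm_0+o(1)\big)I_n'$, where $I_n'$ does not depend on
$\varphi$. Hence $\int\psi(s+\theta W)\,d\nu(s)$ is the same for all $W$ in the
support of $m_0$. This support has no isolated points. So the closed group of
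translations preserving $\nu$ is not discrete, and it contains a real line. Thus
$(Z,\nu)$ is flat.

The line $E_2$ lies in the cone $|dw|\le|dz|$ on a subset of $B$ of positive
measure, and $\gamma_m$ preserves this cone. So the same holds in every
neighborhood of $p$. Near $p$, the line $\ker dZ$ is outside the cone.

\emph{Step 2: almost every $\nu_{\hat y}$ is flat.} Let $(\pi,\nu)$ be any
splitting. Let $A$ be a compact set of positive measure on which $E_2$ is
continuous and different from $\ker d\pi$. For almost every $\hat y$, there are
infinitely many $n$ such that $y_{-n}\in A$ and $\hat y_{-n}$ has uniform
constants. For these $n$,
\[\pi\circ\gamma_n=\pi(y_{-n})+b_n(z+o(1)),\qquad
b_n=d\pi\big(D\Phi_n(0)\,\partial_z\big).\]
Lemma~\ref{lm:closed} gives, near $0$,
\begin{equation}\label{eq:blow}
d^n\,\nu\big(\pi(y_{-n})+b_n\,\cdot\,\big)\longrightarrow\nu_{\hat y}.
\end{equation}
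Applying this to the splitting of Step 1 proves the claim.

\emph{Step 3: one of $\nu_\hx,\nu_{\hx'}$ charges a line near $0$.} Choosing the
typical pasts again if needed, we may assume that both measures are flat. After
rotations, they have potentials $\varphi_1(\re z_1)$ and $\varphi_2(\re z_2)$ with
$\varphi_i$ convex. Suppose that neither charges a vertical line near $0$. Then the
$\varphi_i$ are $C^1$. By \eqref{eq:split}, the function
\[v=u_\hx-u_{\hx'}=\varphi_1(\re z_1)-\varphi_2(\re z_2)+h,\]
with $h$ pluriharmonic, vanishes on the support of $T$.

We claim that $dv=0$ on $J$. Near a point where $dv\ne0$, small translations across
$\{v=0\}$ move $T$ to currents with support disjoint from that of $T$. Their
products with $T$ vanish, so in the limit $T\wedge T=0$ there. This proves the
claim.

In the coordinates $(z_1,z_2)$ we thus have
$2\,\partial h/\partial z_1=-\varphi_1'(\re z_1)$ on $J$. For every small $s$ in the
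support of $\nu_\hx$, the set $J\cap\{z_1=s\}$ contains the support of
$T\wedge[z_1=s]$, which is uncountable. So the holomorphic function
$\partial h/\partial z_1$ is constant on all these slices, and hence depends only
on $z_1$. It is constant on a vertical segment, hence constant. Then $\varphi_1'$
is constant on the support of $\varphi_1''$ near $0$. This is impossible, because
$\varphi_1''$ has no atoms and has $0$ in its support.

\emph{Step 4: conclusion.} By Step 3, one of the $z_i$ defines a flat splitting
$(\pi,\nu)$ in which $\nu$ charges a vertical line, and $\mu$ charges the preimage
of this line. Apply \eqref{eq:blow} with $A$ inside this preimage. At small scales
the rest of $\nu$ is negligible compared with the line. So almost every
$\nu_{\hat y}$ is a multiple of arc length on a line through $0$.

We may now assume that $\nu_\hx$ and $\nu_{\hx'}$ are both arc length on $i\R$,
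after scaling $z_1$ and $z_2$. Apply \eqref{eq:blow} to both splittings with the
same set $A\subset J$. The squares of $d^nb_{1,n}$ and of $d^nb_{2,n}$ tend to the
same nonzero limit, determined by $\nu_{\hat y}$. The vector $D\Phi_n(0)\partial_z$
spans $E_2(y_{-n})$, so $b_{1,n}/b_{2,n}$ is the value of $dz_1/dz_2$ on
$E_2(y_{-n})$. Since $A$ is arbitrary, $dz_1=\pm dz_2$ on $E_2$ almost everywhere
near $x_0$. One of the foliations $z_1\pm z_2=\text{const}$ is therefore tangent to
$E_2$ on a set of positive measure, and Lemma~\ref{lm:alg} applies.
\end{proof}

\subsection{Maps preserving a pencil of lines}

\begin{proof}[Proof of Theorem~\ref{tm:rigidity}]
Assertion (1) follows from Propositions~\ref{prop:equal}, \ref{prop:slow}
and~\ref{prop:fast}. For (2) we may assume $\chi_1>\chi_2$. The invariant line $V$
is then $E_1$ or $E_2$.

Suppose $V=E_1$, so that the level curves of $z$ are fibers of $\rho$. If $\Xi$
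were transverse to $E_2$, then \eqref{eq:split} would give
$\Xi_\infty\wedge T_\rho=0$, contradicting \eqref{eq:limits}. So $E_2$ is algebraic
by Proposition~\ref{prop:slow}.

Suppose $V=E_2$. Then Proposition~\ref{prop:fast} applies. We are done unless $E_1$
depends on the past and $\nu_\hx$ is a multiple of arc length, which we now assume.
Let $\zeta$ be a coordinate on the base. By \eqref{eq:limits}, near $x_0$ we have
\begin{equation}\label{eq:product}
c\,\mu=\mu_g\otimes\nu_\hx\quad\text{in the coordinates }(\zeta,z).
\end{equation}
We also have $\mu=T\wedge T_\rho$ \cite{DTaf}. By continuity of slices, for every
$\zeta$ near $\zeta_0=\rho(x_0)$ in the Julia set $J_g$, the measure
$T\wedge[\rho^{-1}(\zeta)]$ has an analytic arc as its local support. For periodic
$\zeta$, this is the equilibrium measure of the return map on the fiber, which is a
polynomial. By Fatou's theorem, this polynomial is conjugate to a monomial or, up
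to sign, to a Chebyshev polynomial.

Lift $f$ to $(x,y)\mapsto(F_1(x),F_2(x,y))$, with $x\in\C^2$ and $F_2$ monic in
$y$. The fiberwise B\"ottcher coordinate $\varphi$ is the limit of the $d^n$-th
roots of the last coordinate of the $n$-th iterate. Its inverse is a formal series
\[y=\varphi+l(x)+q(x)\varphi^{-1}+\sum_{j\ge2}q_j(x)\varphi^{-j},\]
whose coefficients are homogeneous polynomials in $x$. For the polynomials just
found, the $q_j$ vanish. So they vanish on infinitely many lines, hence
identically.

Replace $y$ by $y-l$. Then $F_2=\varphi^d+(q\circ F_1)\varphi^{-d}$. Since
$\varphi^d+q^d\varphi^{-d}$ is a polynomial in $y$, we get $q\circ F_1=q^d$. If
$q\not\equiv0$, the level curves of $y^2/q$ form a second invariant foliation, and
we are done.

It remains to exclude $q\equiv0$, that is, $F_2=y^d$. In this case
$\chi_2=\log d$, and $\chi_1>\log d$ is the exponent of $g$. Let $G$ be the escape
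rate of $F_1$ and put $\psi=\log|y|-G(x)$. Then $\psi\circ f=d\psi$, so $\psi=0$ on
$J$. Let $\psi_\hx(\zeta)$ be the restriction of $\psi$ to the curve $\{z=0\}$. We
have $dd^c\psi_\hx=-\mu_g$. By \eqref{eq:product}, $\psi_\hx=0$ on $J_g$ near
$\zeta_0$.

For two pasts with different fast lines, $\psi_\hx-\psi_{\hx'}$ is harmonic,
vanishes on $J_g$, and has nonzero differential at $\zeta_0$. So near $\zeta_0$ the
set $J_g$ lies in a smooth analytic arc. By ergodicity, this holds at almost every
point. Let $s$ be the Schwarz reflection in this arc. It commutes with $g$ and
preserves $\mu_g$. So $\psi_\hx-\psi_\hx\circ s$ is harmonic, and its differential
$\Delta(\hx)$ at $\zeta_0$ satisfies
\[|\Delta(\hx)|=d^ne^{-n\chi_1+o(n)}\,|\Delta(\hx_{-n})| .\]
By recurrence, $\Delta=0$ almost everywhere. But $\psi_\hx-\psi_{\hx'}$ is odd under
$s$, so $\Delta(\hx)-\Delta(\hx')$ is twice its differential, which is nonzero. This
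contradiction ends the proof.
\end{proof}

\section{Lower bounds for canonical heights in families}

\subsection{Maps preserving a web}

We call an endomorphism $f$ of $\p^2$ \emph{split} if there are $m\ge1$, a product
$f'=(g_1,g_2)$ of rational maps of degree $d^m$, and a rational self-map $F$ of a
surface $\Gamma$, such that dominant maps $p$ and $p'$ semiconjugate $F$ to $f^m$
and to $f'$. Replacing $\Gamma$ by the normalization of its image under $(p,p')$,
we may assume that $\Gamma$ is normal and projective, that $p,p'$ are morphisms,
and that $F$ is a finite morphism.

If $g_1$ and $g_2$ are Latt\`es maps, so is $f$. Indeed,
$p_*p'^*(\mu_{g_1}\otimes\mu_{g_2})$ is then an absolutely continuous measure of
maximal entropy for $f^m$.

\begin{lemma}\label{lm:webs}
If $f$ has an invariant web which is not a single pencil of lines, then $f$ is a
Latt\`es map or is split.
\end{lemma}

\begin{proof}
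We freely replace $f$ by an iterate. A lift of $f$ to a generically finite cover has
dynamical degrees $d$ and $d^2$. So if it preserves a fibration, it has degree $d$
on the base and on the fibers. Each component of the web carries a tautological
foliation, which is invariant under the lift of $f$.

Suppose that one of these foliations has no rational first integral. By
\cite[Theorem~A and \S4]{FP}, after a finite cover and a birational conjugacy, the
lift is an affine self-map $\phi$ of a commutative algebraic group $A$ of dimension
$2$. The constraint on degrees excludes additive subgroups. Three cases remain.
\begin{itemize}
\item If $A$ is an abelian surface, Haar measure projects to $\mu$, and $f$ is a
Latt\`es map.
\item If $A$ is an extension of an elliptic curve by $\mathbb G_m$, the eigenvalues
of $\phi$ have moduli $d$ and $\sqrt d$. So the extension splits equivariantly up to
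isogeny, and $f$ is split.
\item If $A=\mathbb G_m^2$, let $\Gamma$ be the normalization of $\p^2$ in $\C(A)$.
Then $\phi$ is a finite endomorphism of $\Gamma$. It permutes the finitely many
prime divisors along which some character has nonzero order. The corresponding order
vectors span $\R^2$, since every nontrivial character has a zero. So a power of the
matrix of $\phi$ is diagonalizable with positive eigenvalues. These have equal
moduli, so that power is scalar, and $f$ is split.
\end{itemize}

Suppose now that all invariant webs have algebraic leaves. By
\cite[Theorem~C]{FP}, a map preserving a pencil of curves other than a pencil of
lines also preserves a pencil of lines. So there is an invariant web $\mathcal W$ of
degree at least $2$ over $\p^2$. Take a periodic component of
$\mathcal W\times_{\p^2}\mathcal W$ that dominates $\p^2$ and is not in the diagonal.
It carries two transverse invariant fibrations. Their bases have endomorphisms of
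degree $d$, so they have genus at most $1$. Replacing an elliptic base by its
quotient by $\pm1$, we see that $f$ is split.
\end{proof}

\subsection{From rigidity to lower bounds}

We consider a family $f$ on $X=\p^2$ or $\p^1\times\p^1$, in one of the following
situations.
\begin{itemize}
\item[(a)] $k=\Qb$, $S$ is a curve, $\Y$ is the graph of $a$, and
$\hh_{f_{t_j}}(a(t_j))\to0$ for a sequence of distinct $t_j$.
\item[(b)] $k=\C$, $S$ is a curve, $\Y$ is the graph of $a$, and $a(t_j)$ is
preperiodic for a sequence of distinct $t_j$.
\item[(c)] $k=\Qb$, $Y_\eta$ is an irreducible curve, and the essential minimum of
$\hh_{f_{t_j}}$ on $Y_{t_j}$ tends to $0$. Here $(t_j)$ is generic in $S$, and small
for a nef adelic line bundle $\bar M$ with $c_1(\bar M)^{\dim S}\neq0$.
\end{itemize}
These conditions persist when $f$ is replaced by an iterate, or $S$ by a dense open
subset or a finite cover.

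In (a) and (b), if $a_\eta$ is not preperiodic, then it has positive height.
Indeed, by \cite{GV2}, a point of height zero has an iterate which is a constant
point of an isotrivial periodic subvariety. Its canonical height and its
preperiodicity are then independent of $t$, outside a finite set. The same applies
to $\rho\circ a$ for any factor $\rho$. Recall also that $\hh_{f_\eta}(a_\eta)$ is
the mass of $a^*\hT$ \cite{GV2}.

\begin{lemma}\label{lm:apply}
In each situation, assume that $Y_\eta$ has a Zariski dense orbit and is not a fiber
of any of the given factors. Then $f_\eta$ is defined over a subfield of
$\overline{k(S)}$ having an embedding in $\C$ under which $f_\eta$ has an admissible
current proportional to these factors.
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition~\ref{prop:current}. In (a), take $W$ to be a
point and $\bar M=a^*\bar L$. The required measures are nonzero by the remark above.
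In (c), take $W=S$ and $\bar N=\bar M$, and choose a generic sequence of small points
on the curves $Y_{t_j}$.

In (b), the data are defined over $\Qb(W)$ for some variety $W$. Spread them out over
a relative curve $\mathcal S\to W$. Let $\bar N$ be the pull-back of the standard
metrized $\mathcal O(1)$ by a quasi-finite map $W\to\p^{\dim W}$, and put
$\bar M=a^*\bar L+\bar N$. The $t_j$ are algebraic over $\Qb(W)$, so they give
infinitely many multisections of $\mathcal S\to W$ along which $a$ is preperiodic.
Points of $\bar N$-height zero are Zariski dense in each of them. This gives a
generic small sequence. For $m_W$-almost every $w$, the family over $\mathcal S_w$ is
a field conjugate of the original one. So $a$ and the $\rho\circ a$ have positive
height there, and the required measures are nonzero.
\end{proof}

Having an invariant web, being a Latt\`es map and being split do not depend on the
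algebraically closed field over which a map is considered. We can therefore use
Lemma~\ref{lm:apply} to study $f_\eta$.

\begin{proof}[Proof of the Main Theorem and of Theorems~\ref{tm:complex}
and~\ref{tm:curves}]
Suppose that the Main Theorem fails. Then there are distinct $t_j$ with
$\hh_{f_{t_j}}(a(t_j))\le j^{-1}\max\{1,h_S(t_j)\}$. By \eqref{eq:limit}, $h_S(t_j)$
is bounded, so we are in situation (a). Theorem~\ref{tm:complex} is situation (b),
and its assertion on the height was proved above.

Suppose that Theorem~\ref{tm:curves} fails, and take a generic sequence $(t_j)$
satisfying the analogous inequality. The Deligne pairing
$\bar M=\langle\bar L|_\Y,\bar L|_\Y\rangle$ is nef, has curvature $T_\Y$, and has
height $2\deg(Y_t)\,\hh_{f_t}(Y_t)$ \cite{YZ}. Since
$h_{\bar M}\ge\varepsilon h_S-C$ on an open set, $h_S(t_j)$ is bounded and
$\hh_{f_{t_j}}(Y_{t_j})\to0$. By Zhang's inequality \cite{Z1}, the essential minimum
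of $Y_{t_j}$ is at most twice its height. So we are in situation (c).

In all three cases we assume that $Y_\eta$ is a non-preperiodic point on no special
curve, or a curve that is not weakly special, and we derive a contradiction. In
particular, the orbit of $Y_\eta$ is Zariski dense.

\emph{The map $f_\eta$ is not a Latt\`es map.} Otherwise, lift $Y_\eta$ to
$Y'\subset A$. The canonical height pulls back to a N\'eron--Tate height. The Galois
morphism $\theta$ is ramified along a curve. This curve is fixed pointwise by a
nontrivial affine automorphism, so it is elliptic. Thus $A$ is isogenous to a product
of elliptic curves.

In (a), the relative Bogomolov theorem for products of elliptic curves \cite{K} shows
that $Y'$ lies in a proper algebraic subgroup. In (b), the same follows from the
relative Manin--Mumford theorem \cite{GH}. In (c), we use \cite{GGK}: the essential
minimum of a curve in a polarized abelian surface is bounded below in terms of its
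degree, unless the curve is a translate of an elliptic curve. So $Y'$ is such a
translate. Each conclusion contradicts our assumption.

\emph{The map $f_\eta$ is not split.} Otherwise, take $\Gamma,F,p,p',f'$ as in the
definition, with $m=1$. Let $\mathcal E$ be the union of the curves contracted by $p$
or by $p'$. Since $F$ is finite and open, $F^{-1}(\mathcal E)=\mathcal E$. For large
$C$, the bundle $p^*\mathcal O(C)\otimes p'^*\mathcal O(-1,-1)$ has no base point
outside $\mathcal E$. Iterating the resulting inequality of Weil heights gives, in
(a) and (c),
\[\hh_{f'_t}\circ p'\le C\,\hh_{f_t}\circ p\quad\text{on }
\Gamma_t\setminus\mathcal E_t\]
for all $t$ in a dense open subset of $S$. In (b), a point of
$\Gamma_t\setminus\mathcal E_t$ with preperiodic image under $p$ is preperiodic.

Lift $Y_\eta$ to a subvariety of $\Gamma$ of the same dimension. The lift has a dense
orbit, so it is not contained in $\mathcal E$. Its image $Y'$ under $p'$ has a dense
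orbit, and $(f',Y')$ is in the same situation (a), (b) or (c). In (c), the degrees of
the iterates of $Y'$ are unbounded, as are those of $Y_\eta$. So $Y'$ is not a fiber
of a projection.

By Lemma~\ref{lm:apply}, $f'$ has an admissible current proportional to both
projections. Some piece satisfies $0\ne U\wedge T\le\mu$, and $\mu$ charges no curve.
So uncountably many leaves carry mass for $T$. Uncountably many of them are graphs of
injective maps $\varphi$ over one disc meeting $J_{g_1}$, with
$\mu_{g_1}=c\,\varphi^*\mu_{g_2}$ for a fixed $c$. Among these, choose distinct
$\varphi_j$ converging to one of them, $\varphi$. On a smaller disc, the maps
$\varphi^{-1}\circ\varphi_j$ are distinct, preserve $\mu_{g_1}$ and tend to the
identity.

By Levin's theorem \cite[Theorem~1]{Lev}, $g_1$ is a Latt\`es map, or is conjugate to
a power map or, up to sign, to a Chebyshev polynomial. The same holds for $g_2$. The
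two measures are locally isomorphic, and $f_\eta$ is not a Latt\`es map, so neither
$g_i$ is a Latt\`es map. Passing to a cover of $\Gamma$ and to an iterate, we may
assume that $f'(x,y)=(x^d,y^d)$.

In (a) and (b), $Y'$ now lies in a torsion coset of dimension at most $1$ in
$\mathbb G_m^2$, by Zhang's theorem \cite{Z1} and the Ihara--Serre--Tate theorem
respectively. So its orbit is not dense. In (c), we use \cite{BZ}: the essential
minimum of a curve in $\mathbb G_m^2$ that is not a coset is bounded below in terms
of its degree. So $Y'$ is a coset, and its iterates have bounded degree. Both
conclusions are contradictions.

\emph{End of the proof.} By Lemma~\ref{lm:apply} and Theorem~\ref{tm:rigidity}(1),
$f_\eta$ has an invariant web. By Lemma~\ref{lm:webs}, its only invariant web is a
pencil of lines. After a finite base change, this pencil defines a factor $\rho$ of
the family. If $Y_\eta$ is a curve, it is not a fiber of $\rho$, since it is not
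weakly special. Apply Lemma~\ref{lm:apply} with this factor.
Theorem~\ref{tm:rigidity}(2) gives a second invariant web, which is the final
contradiction.
\end{proof}

\end{document}
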